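\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\I}{\mathbb I}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\ii}{{\rm i}}
\newcommand{\op}{{\rm op}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{\bf Edge statistics for non-normal deformations of GinUE\\
and their sharp universality}
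\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the edge correlation functions of the complex Ginibre ensemble
deformed by a deterministic matrix that need not be normal. One formula covers
critical edges, regular edges and the crossover between them. The limiting point
processes are universal for i.i.d.\ entries with
$\PP(|\xi|>t)=o(t^{-8/3})$, and this tail condition is necessary already at the
edge of the circular law. We also prove that the critical processes are not
determinantal. The critical statistics were previously known only for normal
deformations and entries with all moments finite.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

The object of this paper is the $N\times N$ random matrix
\begin{equation}\label{model}
X=X_0+N^{-1/2}\,\Xi ,
\end{equation}
where $X_0$ is deterministic and $\Xi=[\xi_{ij}]$ is as follows.

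\begin{definition}\label{def}
The $\xi_{ij}$ are independent, with $\E\xi_{ij}=\E\xi_{ij}^2=0$ and
$\E|\xi_{ij}|^2=1$. If they are Gaussian, we write $G$ for $\Xi$, call $X$ a
deformed GinUE, and denote by $R_N^{(n)}$ the $n$-point correlation function of
its eigenvalues.
\end{definition}

Away from the spectrum of $X_0$, the edge of the spectrum of $X$ is the curve
$N^{-1}\Tr|X_0-z|^{-2}=1$. Erd\H{o}s and Ji \cite{EJ} showed that the limiting
density either jumps across this curve or vanishes quadratically; see also
\cite{AK}. We call these edge points \emph{regular} and \emph{critical}.

At regular points one finds the GinUE edge statistics. For $X_0=0$ this was proved
by Tao and Vu \cite{TV} under moment matching and by Cipolloni, Erd\H{o}s and
Schr\"oder \cite{CES} without it. Deformations were treated by Liu and Zhang
\cite{LZ22,LZ24} and, for general $X_0$, by Campbell, Cipolloni, Erd\H{o}s and Ji
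\cite{CCEJ}. These universality results assume finite moments of all orders.

The critical statistics were discovered by Liu and Zhang \cite{LZ}, after a
related computation for characteristic polynomials in \cite{BGN}. Their theorem
concerns Gaussian entries and a normal $X_0$ with finitely many distinct
eigenvalues, and the limit depends on a shape parameter $\chi$ with $|\chi|\le1$.
Cipolloni, Erd\H{o}s and Ji \cite{CEJ} extended it to entries with all moments
and to general normal $X_0$, provided that the shape parameter converges at a
polynomial rate to a limit with $|\chi|<1$. They also showed that non-normal
matrices realize every value of $|\chi|$. Both papers leave non-normal
deformations open, and both remark that the limit does not appear to be
determinantal.

We settle these two questions, and we find the exact tail condition for edge
universality. It is the non-Hermitian counterpart of the criterion
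$\PP(|\xi|>t)=o(t^{-4})$ of Lee and Yin \cite{LY} for Wigner matrices. Our
exponent $8/3$ also occurs at the lower edge of sample covariance matrices, in the
work of Bao, Lee and Xu \cite{BLX}.

{\bf Notation.} We write $\langle E\rangle=N^{-1}\Tr E$. The norms $\|E\|$,
$\|E\|_\op$ and $\|E\|_3=(\sum|E_{kl}|^3)^{1/3}$ are the Hilbert--Schmidt,
operator and entrywise $\ell^3$ norms. The letter $C$ denotes constants independent
of $N$, and $N$ is always large. Point processes carry the vague topology.

\subsection{Main results}

After a translation, the edge point is the origin. A variance $\tau/N$ can be
absorbed by dividing $X$ by $\sqrt\tau$. Fix an integer $r\ge0$ and let
\[
X_0={\rm diag}(A,D),\qquad A\in\C^{(N-r)\times(N-r)},\quad D\in\C^{r\times r},
\]
where both blocks may depend on $N$. Put
\[
B=A^{-1},\qquad p_{jk}=\big\langle (B^*)^{j+1}B^{k+1}\big\rangle,\qquad
P_1=\big\langle (B^*B)^2\big\rangle,\qquad \nu=\sqrt{N/P_1}.
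\]
Our only assumption on $X_0$ is that, for some constant $C_0$,
\begin{equation}\label{ass}
\|A\|_\op,\ \|A^{-1}\|_\op\le C_0,\qquad |p_{00}-1|\le C_0N^{-1/2},\qquad
\|D\|\le C_0N^{-1/4}.
\end{equation}
Exactly critical points are those with $p_{01}=0$. The local scale is any
$\eps=\eps_N$ with
$C_0^{-1}\le\eps\,(N^{1/2}|p_{01}|+N^{1/4})\le C_0$. The parameters
$\vartheta_N=(\hat\tau,a,\chi,\gamma,\kappa,\hat D)$ are
\[
\hat\tau=\nu(p_{00}-1),\quad a=\nu\eps p_{01},\quad \chi=\frac{p_{20}}{p_{11}},\quad
\gamma=\frac{p_{11}}{P_1},\quad \kappa=(NP_1)^{1/4}\eps,\quad \hat D=(NP_1)^{1/4}D.
\]
They stay in a compact subset of $\{\gamma>0,\ \kappa\ge0,\ |a|+\kappa>0\}$. Set
$c=\gamma\kappa^2=\nu\eps^2p_{11}$ and
\[
s(z,w)=\hat\tau+az+\bar aw+c\,(\bar\chi z^2+zw+\chi w^2).
\]

The limit is a matrix integral. Let $\hat Z={\rm diag}(\hat z_1,\dots,\hat z_n)$,
let $T$ be a strictly upper triangular $n\times n$ matrix, and let
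$Y\in\C^{n\times n}$, $W\in\C^{r\times n}$. With $M=\hat Z+T$, define
\begin{align*}
S&=\hat\tau\I_n+aM+\bar aM^*+c\big(\bar\chi M^2+M^*M+\chi (M^*)^2\big),\\
\mathcal D&=a\I_{n^2}+c\bar\chi\,(\hat Z\otimes\I_n+\I_n\otimes M)+c\,\I_n\otimes M^*,\\
F&=-\tfrac12\Tr(S+W^*W)^2-\|\hat DW-\kappa WM\|^2-\tfrac12\Tr(YY^*)^2
+\sum_{i,j}s(\hat z_j,\overline{\hat z_i})\,|Y_{ij}|^2 .
\end{align*}
For a square matrix $E$ put
\[
\cL(E;Z,Y)=\begin{bmatrix}\I_n\otimes E-Z\otimes\I&-Y^*\otimes\I\\
Y\otimes\I&\I_n\otimes E^*-Z^*\otimes\I\end{bmatrix},
\]
and let
\[
\mathcal K=\begin{bmatrix}\mathcal D&\kappa Y^*\otimes\I_n\\
-\gamma\kappa Y\otimes\I_n&\mathcal D^*\end{bmatrix},\qquad
h(\mathcal K)=\begin{bmatrix}\cL(\hat D;\kappa\hat Z,Y)&\I_{2n}\otimes W\\
-\kappa\,\I_{2n}\otimes W^*&\mathcal K\end{bmatrix}.
\]
Finally,
\begin{equation}\label{rho}
\rho^{(n)}_\vartheta(\hat z_1,\dots,\hat z_n)=
\frac{\prod_{i<j}|\hat z_i-\hat z_j|^2}{(2\pi)^{n/2}\,\pi^{n(n+r)+n(n+1)/2}}
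\iiint\det h(\mathcal K)\,e^{F}\dd W\dd T\dd Y .
\end{equation}
If $r=0$, then $W$ is absent, $h(\mathcal K)=\mathcal K$, and \eqref{rho} depends
only on the polynomial $s$.

\begin{theorem}\label{thmG}
For a deformed GinUE satisfying \eqref{ass} and for every $n$,
\[
\eps^{2n}R_N^{(n)}(\eps\hat z_1,\dots,\eps\hat z_n)
=\rho^{(n)}_{\vartheta_N}(\hat z_1,\dots,\hat z_n)+O(N^{-1/4}),
\]
uniformly in $X_0$ and in $\hat z_1,\dots,\hat z_n$ in compact sets. The function
$\rho^{(n)}_\vartheta$ is locally Lipschitz in $\vartheta$. If
$\vartheta_N\to\vartheta$, the eigenvalues of $X/\eps$ converge in law to the
unique point process $\mathcal P_\vartheta$ with correlation functions \eqref{rho}.
\end{theorem}

\begin{theorem}\label{thmU}
Let $\Xi$ be as in Definition \ref{def}, and let $\psi(u)=\min(u^2,u^3)$.

{\rm(i)} Assume \eqref{ass}, $\vartheta_N\to\vartheta$, and
\begin{equation}\label{lind}
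N^2\max_{i,j}\E\,\psi\big(N^{-3/4}|\xi_{ij}|\big)\to0 .
\end{equation}
Then the eigenvalues of $X/\eps$ converge in law to $\mathcal P_\vartheta$. If all
entries are distributed as one variable $\xi$, then \eqref{lind} follows from
\begin{equation}\label{tail}
\lim_{t\to\infty}t^{8/3}\,\PP(|\xi|\ge t)=0 .
\end{equation}

{\rm(ii)} Let all entries be distributed as $\xi$, and suppose that \eqref{tail}
fails. Then there are $z_0=z_0(N)$ on the unit circle such that the points
$\sqrt N(\lambda/z_0-1)$, where $\lambda$ runs over the eigenvalues of
$N^{-1/2}\Xi$, do not converge in law to the GinUE edge process.
\end{theorem}

Thus \eqref{tail} is necessary and sufficient for universality to hold at all edge
points of all deformations satisfying \eqref{ass}.

\begin{theorem}\label{thmD}
Let $r=0$, $a=0$, $c=1$. For no $\chi\in\C$ and $\hat\tau\in\R$ is there a kernel
$K:\C^2\to\C$, Hermitian or not, such that
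$\rho^{(n)}_\vartheta=\det[K(\hat z_i,\hat z_j)]_{i,j=1}^n$ almost everywhere for
all $n\le6$.
\end{theorem}

\begin{example}
Let $B$ be a direct sum of copies of
$(1+t^2/2)^{-1/2}\left[\begin{smallmatrix}1&t\\0&-1\end{smallmatrix}\right]$ with
$t\in\R$. Then $p_{00}=1$, $p_{01}=0$ and $\chi=1+t^2/2$. For $t\neq0$ this shape
cannot come from a normal matrix. Diagonal blocks with entries
$\pm e^{\pm\ii\varphi}$ give $\chi=\cos2\varphi$. Rotating $A$ and dilating it by
$1+O(N^{-1/2})$, we see that every $(\chi,\hat\tau)\in\C\times\R$ occurs at a
critical point.
\end{example}

\begin{remark}
Theorem 1.2 of \cite{LZ} is the case where $A$ is normal with finitely many
distinct eigenvalues, $D=0$ and $\eps=(NP_1)^{-1/4}$. There $\gamma=\kappa=1$ and
$a=0$, up to $O(N^{-1/2})$, and \eqref{rho} is a shorter form of the limit in
\cite{LZ}. If $r=0$ and $|p_{01}|\gg N^{-1/4}$, then $c\to0$. Scalar matrices $X_0$
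have the same limiting parameters, so the limit is the GinUE edge process in affine
coordinates. For $r=0$ the density is, with $s=s(z,\bar z)$,
\begin{equation}\label{rho1}
\rho^{(1)}_\vartheta(z)=\frac1{\pi\sqrt{2\pi}}\int_0^\infty
\big(|\partial_zs|^2+cu\big)\,e^{-(u-s)^2/2}\dd u .
\end{equation}
\end{remark}

\begin{remark}
For non-Gaussian entries we prove convergence in law of the point process. We do
not prove convergence of its correlation functions, which is the form of the
results in \cite{CES,CCEJ,CEJ}. Theorem \ref{thmU}(ii) is proved at the edge of the
circular law. At critical points we show only that $o(t^{-8/3})$ cannot be weakened
to $O(t^{-8/3})$; see Remark \ref{lac}. Real matrices are not treated.
\end{remark}

\subsection{Proof sketch and article structure}

As in \cite{LZ22,LZ,MO}, we start from the partial Schur decomposition and the
duality formula for characteristic polynomials. We then read the integral over
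orthonormal frames $V$ as the density of $V^*V$ for a Gaussian matrix $V$, and apply
a local limit theorem. This replaces the maximum lemmas and the Laplace analysis of
\cite{LZ}, where normality was used. A Fourier treatment of the constraint on $V$
also appears in \cite{MO}. These steps occupy Sections \ref{sec2} and \ref{sec3}.

Section \ref{sec4} proves Theorem \ref{thmU} by a Lindeberg replacement with two
matching moments, in the spirit of \cite{TV,CES}, along the Bernoulli interpolation
of \cite{KY}. It uses neither Girko's formula nor a local law. We follow the
$\ell^3$ norm of the resolvent on a small circle, and a one-sided inequality means
that this norm must be estimated only for Gaussian entries. Section \ref{sec5}
proves Theorem \ref{thmD} by continuing \eqref{rho} to complex values of
$\overline{\hat z_j}$.

\section{Reduction to Gaussian quadratic forms}\label{sec2}

\subsection{Integral representation}

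Let $Z={\rm diag}(z_1,\dots,z_n)$. The duality formula (\cite[Eq.~(40)]{Gr}, also
used in \cite{LZ}) states that for every square matrix $E$, with $G$ of the same
size,
\begin{equation}\label{dual}
\E\prod_{j=1}^n\big|\det(E+N^{-1/2}G-z_j)\big|^2
=\Big(\frac N\pi\Big)^{n^2}\int_{\C^{n\times n}}
e^{-N\|\tilde Y\|^2}\det\cL(E;Z,\tilde Y)\dd\tilde Y .
\end{equation}
In particular,
\begin{equation}\label{dual1}
\E|\det(E+N^{-1/2}G)|^2=\int_0^\infty Ne^{-Nu}\det(u+EE^*)\dd u .
\end{equation}

The partial Schur decomposition (see \cite{LZ22,MO}) writes $X$, in an orthonormal
basis $(V,V_\perp)$ with $V\in\C^{N\times n}$, as
$\left[\begin{smallmatrix}\tilde M&K\\0&X'\end{smallmatrix}\right]$. Here
$\tilde M=Z+\tilde T$ and $\tilde T$ is strictly upper triangular. The volume
element is
\[
\pi^{-n}\prod_{i<j}|z_i-z_j|^2\prod_j|\det(X'-z_j)|^2\;\delta(V^*V-\I_n)
\dd V\dd Z\dd\tilde T\dd K\dd X',
\]
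where $\delta$ refers to the measure $\prod{\rm d}H_{ii}\prod_{i<j}{\rm d}^2H_{ij}$
on Hermitian matrices. Integrating out $K$ and $X'$ gives
\begin{multline}\label{schur}
R_N^{(n)}(z_1,\dots,z_n)=\pi^{-n}\Big(\frac N\pi\Big)^{nN}\prod_{i<j}|z_i-z_j|^2
\iint\delta(V^*V-\I_n)\,e^{-N\|X_0V-V\tilde M\|^2}\\
\times\E\prod_j\big|\det(V_\perp^*X_0V_\perp+N^{-1/2}G-z_j)\big|^2\dd V\dd\tilde T .
\end{multline}

Now let $|z_j|\le1/(2C_0)$, and abbreviate $\cL_E=\cL(E;Z,\tilde Y)$. At $Z=0$ the
matrix $\cL_A^*\cL_A$ is block diagonal and at least $C_0^{-2}$. Hence
\begin{equation}\label{Linv}
\|\cL_A^{-1}\|_\op\le2C_0\qquad\text{for every }\tilde Y .
\end{equation}
Let $\Omega$ be an $(N-r)\times n$ matrix of independent complex Gaussians of
variance $1/N$, and let $V_1$ solve
\[
\mathsf LV_1:=AV_1-V_1\tilde M=\Omega .
\]
The operator $\mathsf L$ is block triangular with diagonal blocks $A-z_j$. Put
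\[
\mathcal F=\frac{e^{-N\|\tilde Y\|^2}\det\cL_A}{\prod_j|\det(A-z_j)|^2},\qquad
\mathcal H=(\I_{2n}\otimes V_1^*)\,\cL_A^{-1}(\I_{2n}\otimes V_1).
\]

\begin{proposition}\label{rep}
With $V_0$ ranging over $\C^{r\times n}$,
\begin{multline*}
R_N^{(n)}=\pi^{-n}\Big(\frac N\pi\Big)^{n(n+r)}\prod_{i<j}|z_i-z_j|^2
\iiint e^{-N\|DV_0-V_0\tilde M\|^2}\mathcal F\\
\times\E\Big[\delta(V_1^*V_1+V_0^*V_0-\I_n)
\det\begin{bmatrix}\cL_D&\I_{2n}\otimes V_0\\-\I_{2n}\otimes V_0^*&\mathcal H\end{bmatrix}
\Big]\dd V_0\dd\tilde T\dd\tilde Y .
\end{multline*}
\end{proposition}

\begin{proof}
Insert \eqref{dual} in \eqref{schur}. In the basis $(V,V_\perp)$ one sees that
\[
\det\cL_{V_\perp^*X_0V_\perp}
=\det\begin{bmatrix}\cL_{X_0}&\I_{2n}\otimes V\\-\I_{2n}\otimes V^*&0\end{bmatrix}.
\]
Split $V$ into $V_1$ and $V_0$, so that $\cL_{X_0}=\cL_A\oplus\cL_D$, and take the
Schur complement of $\cL_A$. The substitution $\Omega=\mathsf LV_1$ has Jacobian
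$\prod_j|\det(A-z_j)|^2$.
\end{proof}

\subsection{Local limit lemma}

Let $w$ be a vector of at most $CN$ independent complex Gaussians of variance
$1/N$. For a matrix $K$ put $q(K)=\sqrt N\,(w^*Kw-\langle K\rangle)$.

\begin{lemma}\label{llt}
Let $H_1,\dots,H_m$ be Hermitian matrices and $K_1,\dots,K_l$ arbitrary matrices,
all of operator norm at most $C$. Assume that
$\Sigma=[\langle H_\alpha H_\beta\rangle]\ge C^{-1}\I_m$, and let
$\mathbf q=(q(H_\alpha))_{\alpha\le m}$. For each $k$ and large $N$, the density
$\E[\delta(\mathbf q-y)\prod_iq(K_i)]$ is continuous in $y\in\R^m$ and is
$O((1+|y|)^{-k})$. For $l=0$ it differs from the centered Gaussian density with
covariance $\Sigma$ by $O(N^{-1/2})$, uniformly in $y$.
\end{lemma}

\begin{proof}
Let $H=\sum t_\alpha H_\alpha$ have eigenvalues $h_j$. Then
\[
\varphi(t):=\E e^{\ii t\cdot\mathbf q}=\prod_je^{-\ii h_j/\sqrt N}(1-\ii h_j/\sqrt N)^{-1}.
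\]
Since $|h_j|\le C|t|$ and $\sum h_j^2\ge N|t|^2/C$, at least $N/C$ of the $|h_j|$
exceed $|t|/C$. Hence $|\varphi(t)|\le(1+|t|^2/(CN))^{-N/C}$.

With $K=\ii H+\sum u_iK_i$ we have
$\log\E e^{q(K)}=-\Tr\log(1-K/\sqrt N)-\Tr K/\sqrt N$. Because
$\|(1-\ii H/\sqrt N)^{-1}\|_\op\le1$, the first $u$-derivatives at $u=0$ are
$O(|t|)$, and those of order $j\ge2$ are $O(N^{1-j/2})$. Therefore
\[
\Big|\E\,e^{\ii t\cdot\mathbf q}\prod_iq(K_i)\Big|\le C(1+|t|)^l|\varphi(t)|,
\]
and the right side has a bounded integral. Fourier inversion proves the case $k=0$.
Multiplying the density by $y_\alpha$ adds a factor $q(H_\alpha)$, which gives
general $k$. The last claim follows by Fourier inversion from
$\log\varphi(t)=-\frac12t\cdot\Sigma t+O(|t|^3N^{-1/2})$ for $|t|\le\sqrt N/C$.
\end{proof}

\section{Proof of Theorem \ref{thmG}}\label{sec3}

In \eqref{schur}, the expectation and the total mass of
$(N/\pi)^{nN}\delta(V^*V-\I_n)\dd V$ are at most $C^N$. Also
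$\|X_0V-V\tilde M\|\ge\|\tilde T\|-C$. For a large constant $C_1$, the region
$\|\tilde T\|>C_1$ therefore contributes $O(e^{-N})$. From now on
$\|\tilde T\|\le C_1$, so that $\mathsf L$ and $\mathsf L^{-1}$ are bounded. Put
\[
Z=\eps\hat Z,\quad\tilde T=\eps T,\quad\tilde Y=(NP_1)^{-1/4}Y,\quad V_0=\nu^{-1/2}W,
\quad\Lambda=1+\|T\|+\|Y\|+\|W\| ,
\]
and
\[
S_N=\nu(\E V_1^*V_1-\I_n),\qquad Q=\nu(V_1^*V_1-\E V_1^*V_1).
\]
In Proposition \ref{rep}, multiply the first $2nr$ rows of the determinant by
$(NP_1)^{1/4}$ and the last $2n^2$ rows by $\eps\nu$. This absorbs all Jacobians:
\begin{multline}\label{scaled}
\eps^{2n}R_N^{(n)}=\frac{\prod_{i<j}|\hat z_i-\hat z_j|^2}{\pi^{n(n+r+1)}}
\iiint e^{-\|\hat DW-\kappa WM\|^2}\mathcal F\\
\times\E\big[\delta(Q+S_N+W^*W)\det h(\eps\nu\mathcal H)\big]\dd W\dd T\dd Y+o(N^{-1}).
\end{multline}

\subsection{Taylor expansions}

{\bf Step 1: The factor $\mathcal F$.}
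Let $B_j=(A-z_j)^{-1}$ and $\mathbf B={\rm diag}(B_1,\dots,B_n)$. Expanding $B_j$ in
powers of $z_j$ and using $\nu\eps^3=O(N^{-1/4})$, we get
\begin{equation}\label{BB}
\nu\big(\langle B_i^*B_j\rangle-1\big)=s(\hat z_j,\overline{\hat z_i})+O(N^{-1/4}).
\end{equation}
We have $\mathcal F=e^{-N\|\tilde Y\|^2}\det(1+K_1K_2)$, where
$K_1=\mathbf B^*(\tilde Y\otimes\I)$ and $K_2=\mathbf B(\tilde Y^*\otimes\I)$. The
Cauchy--Binet formula and the Cauchy--Schwarz inequality give
\[
|\det(1+K_1K_2)|^2\le\det(1+K_1K_1^*)\det(1+K_2K_2^*).
\]
By \eqref{BB} and \eqref{ass},
\[
\Tr K_iK_i^*\le(N+C\sqrt N)\|\tilde Y\|^2,\quad
\Tr(K_iK_i^*)^2\ge N\|\tilde Y\|^4/C,\quad\|K_i\|_\op\le C\|\tilde Y\| .
\]
Since $\log(1+x)\le x-x^2/(2+2x)$ for $x\ge0$, it follows that
\begin{equation}\label{Fbound}
|\mathcal F|\le\exp\Big(C\|Y\|^2-\frac{\|Y\|^4}{C(1+N^{-1/2}\|Y\|^2)}\Big)
\le Ce^{-\|Y\|^2}.
\end{equation}
For $\Lambda\le N^{1/100}$, expanding the logarithm of the determinant gives
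\begin{equation}\label{Fexp}
\log\mathcal F=\sum_{i,j}s(\hat z_j,\overline{\hat z_i})|Y_{ij}|^2
-\tfrac12\Tr(YY^*)^2+O(N^{-1/4}\Lambda^6).
\end{equation}

{\bf Step 2: The constraint.}
For small $\tilde M$ we have $V_1=\sum_{k\ge0}B^{k+1}\Omega\tilde M^k$. So for any
matrix $E$,
\begin{equation}\label{mean}
\E V_1^*EV_1=\sum_{j,k\ge0}\big\langle(B^*)^{j+1}EB^{k+1}\big\rangle
(\tilde M^*)^j\tilde M^k .
\end{equation}
For bounded $E$, the left side has bounded derivatives in $\tilde M$ throughout our
region. Taylor's formula with $E=\I$ therefore gives
\begin{equation}\label{SN}
S_N=S+O(N^{-1/4}\Lambda^3),\qquad S_N=\hat\tau\I_n+aM+\bar aM^*+O(\kappa^2\|M\|^2).
\end{equation}

The $j$-th column of $V_1$ equals $B_j(\Omega e_j+V_1\tilde Te_j)$, and the two
summands are independent. The covariance of $V_1$ is at least $1/(CN)$, because
$\mathsf L$ is bounded. Thus
$\E|V_1e_j|^2\ge\langle B_j^*B_j\rangle+|\tilde Te_j|^2/C$, and
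\[
\Tr(S_N+W^*W)\ge\kappa^2\|T\|^2/C+\|W\|^2-C .
\]
The second formula in \eqref{SN} gives
$|a|\|T\|\le\|S_N+W^*W\|+C(1+\kappa^2\|T\|^2+\|W\|^2)$. As $|a|+\kappa\ge1/C$, we
conclude that
\begin{equation}\label{coer}
\|T\|+\|W\|\le C\big(1+\|S_N+W^*W\|\big).
\end{equation}
The same argument proves \eqref{coer} with $S$ in place of $S_N$, for all $T$ and
locally uniformly in $\vartheta$, because $\Tr S=c\|T\|^2+O(1)$. Hence the
integrand of \eqref{rho} and its $\vartheta$-derivatives decay faster than any power
of $\Lambda$. This proves the Lipschitz claim.

For Hermitian $\Theta$, the variable $\Tr(\Theta V_1^*V_1)$ is a Hermitian form in
$\Omega$. Its matrix $H_\Theta$ is bounded and satisfies
\[
\langle H_\Theta^2\rangle\ge\|\Theta\|^2/C,\qquad
\langle H_\Theta^2\rangle=\big(P_1+O(\|\tilde M\|)\big)\|\Theta\|^2 .
\]
So Lemma \ref{llt} applies to $Q$. The covariance of $Q$ is within $O(\eps\Lambda)$
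of that of the density $(2\pi)^{-n/2}\pi^{-n(n-1)/2}e^{-\frac12\Tr Q^2}$.

{\bf Step 3: The determinant.}
By \eqref{Linv}, for all $\tilde Y$,
\[
\cL_A^{-1}=\begin{bmatrix}\I_n\otimes B+Z\otimes B^2&\tilde Y^*\otimes BB^*\\
-\tilde Y\otimes B^*B&\I_n\otimes B^*+Z^*\otimes(B^*)^2\end{bmatrix}
+O(\|Z\|^2+\|\tilde Y\|^2)
\]
in operator norm. By \eqref{mean},
\[
\E V_1^*BV_1=p_{01}\I_n+p_{02}\tilde M+p_{11}\tilde M^*+O(\|\tilde M\|^2).
\]
For $E=B^2$, $BB^*$, $B^*B$, the mean of $V_1^*EV_1$ is respectively $p_{02}\I_n$,
$P_1\I_n$, $p_{11}\I_n$, up to $O(\|\tilde M\|)$. Therefore
\begin{equation}\label{H}
\eps\nu\mathcal H=\mathcal K+O(N^{-1/4}\Lambda^2)+\eps\,\mathcal Q ,
\end{equation}
where the error term is deterministic, and each entry of $\mathcal Q$ is a centered
form $q(K)$ in $\Omega$ with $\|K\|_\op\le C$.

\subsection{Matrix integrals and final proof}

By \eqref{H}, the difference $\det h(\eps\nu\mathcal H)-\det h(\mathcal K)$ is a
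finite sum of products of forms $q(K)$, possibly empty, with coefficients
$O(N^{-1/4}\Lambda^C)$. By Lemma \ref{llt}, \eqref{coer} and \eqref{Fbound}, its
contribution to \eqref{scaled} is $O(N^{-1/4})$.

The remaining integrand is $O(\Lambda^{-k})$ for every $k$. So we may restrict it,
and that of \eqref{rho}, to $\Lambda\le N^{\delta_0}$ for a small
$\delta_0=\delta_0(n,r)>0$. There \eqref{Fexp}, \eqref{SN} and Lemma \ref{llt} give
\[
e^{-\|\hat DW-\kappa WM\|^2}\mathcal F\;\E\,\delta(Q+S_N+W^*W)
=\frac{e^F\big(1+O(N^{-1/4}\Lambda^C)\big)}{(2\pi)^{n/2}\pi^{n(n-1)/2}}+O(N^{-1/2}).
\]
The last error integrates to $O(N^{-1/2+C\delta_0})$. This proves the asymptotic
formula.

Convergence in law and uniqueness follow by the method of moments, once we show
that for fixed $\vartheta$ and $\hat z_j$ in a fixed disc,
\begin{equation}\label{growth}
\rho^{(n)}_\vartheta\le C^{n^2}n^{-n(n-1)/4},\qquad\text{with $C$ independent of $n$.}
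\end{equation}
Suppose first that $c>0$, and put $u=n^{-3/2}(c\|T\|^2+\|W\|^2+\|Y\|^2)$. From
$\Tr E^2\ge(\Tr E)^2/n$ for Hermitian $E$ and $\Tr S=c\|T\|^2+O(n)$, we get
$\operatorname{Re}F\le Cn^2-n^2u^2/C$. The matrix $h$ has size $2n(n+r)$ and
$\|h\|^2\le Cn^{5/2}(1+u)$, so
\[
|\det h|\le\big(C\sqrt n\,(1+u)\big)^{n(n+r)} .
\]
The set $\{u\le u_0\}$ is an ellipsoid of complex dimension $d=n(n+r)+n(n-1)/2$ and
of volume at most $(Cu_0/\sqrt n)^d$. Integrating over $u$ gives \eqref{growth}.

If $c=0$, then $\det h=|a|^{2n^2}\det\cL(\hat D;0,Y)$ does not involve $T$, and the
integral over $T$ is Gaussian and at most $C^{n^2}$. The same computation in
$(W,Y)$, with $d=n(n+r)$ and $|\det h|\le C^{n^2}(\sqrt n\,(1+u))^{nr}$, gives
\eqref{growth} again. \qed

\section{Proof of Theorem \ref{thmU}}\label{sec4}

\subsection{Gaussian resolvent bounds}

In this subsection $X$ is a deformed GinUE, $\|A^{\pm1}\|_\op\le C_0$, and one of
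the following holds:
\begin{itemize}
\item[(a)] condition \eqref{ass} is satisfied and $\Delta=N^{-1/2}$;
\item[(b)] $r=0$, $N^{-1/2}\le\Delta\le N^{-1/3}$ and $p_{00}\le1-\Delta/4$.
\end{itemize}
Case (b) is needed only for part (ii) of the theorem. Put
$L_\Delta=N^{1/6}\Delta^{-1/2}$.

\begin{lemma}\label{res}
There is $q=q(r)>0$ with $\E(\|X^{-1}\|_3/L_\Delta)^q\le C$. In case {\rm(b)} we
also have $R_N^{(1)}(0)\le C\sqrt N/\Delta$.
\end{lemma}

\begin{proof}
For fixed $k\ge0$,
\begin{equation}\label{uint}
\int_0^\infty Ne^{-Nu}\det(1+uB^*B)\,u^k\dd u\le C\Delta^{-1}(N\Delta)^{-k}.
\end{equation}
This follows from \eqref{Fbound} with $n=1$ in case (a), and from
$\det(1+uB^*B)\le e^{Nup_{00}}$ in case (b). By Lemma \ref{llt} with $n=1$, the
density of $|B\Omega|^2$ at $x$ is
\begin{equation}\label{dens}
O\big(\sqrt N\,(1+\sqrt N|x-p_{00}|)^{-k}\big).
\end{equation}
The bound on $R_N^{(1)}(0)$ follows from these two estimates, Proposition \ref{rep}
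and \eqref{Linv}. Write $\cG=X^{-1}$.

{\bf Step 1: The Hilbert--Schmidt norm.}
Let $b$ be an independent Gaussian vector with entries of variance $1/N$. Given $X$,
the vector $x=\cG b$ has density $(N/\pi)^N|\det X|^2e^{-N|Xx|^2}$. Put
$\theta=(1+|x|^2)^{-1}$ and $v=\sqrt\theta\,x$, so that $|v|^2=1-\theta$ and
${\rm d}v=\theta^{N+1}{\rm d}x$. Completing the square in the column $Xx/|x|$ gives
\[
\E|\det X|^2e^{-N|Xx|^2}=\theta^{N+1}e^{-N|X_0v|^2}\,
\E\big|\det\big(X_0(\I-vv^*)^{1/2}+N^{-1/2}G\big)\big|^2 .
\]
By \eqref{dual1}, the density of $v$ is
\[
\Big(\frac N\pi\Big)^Ne^{-N|X_0v|^2}\int_0^\infty Ne^{-Nu}\det(u+X_0^*X_0)
\big(\theta+u\,v^*(u+X_0^*X_0)^{-1}v\big)\dd u .
\]
Split $v=(v_1,v_0)$ with $v_0\in\C^r$. The last bracket is at most
$\theta+|v_0|^2+Cu$, and $\det(u+D^*D)\le(u+CN^{-1/2})^r$. Moreover,
$(N/\pi)^{N-r}|\det A|^2e^{-N|Av_1|^2}$ is the density of $B\Omega$. By \eqref{uint}
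and \eqref{dens}, the density of $\theta$ in case (a) is at most
\[
CN^{(r+1)/2}\int_{\C^r}\big(1+\sqrt N(\theta+|v_0|^2)\big)^{1-k}\dd v_0
\le C\sqrt N\,(1+\sqrt N\theta)^{-2}
\]
for large $k$. In case (b), taking $k=1$ in \eqref{dens} shows that it is at most
$C/\Delta$ on $[0,\Delta/8]$. In both cases $\PP(|\cG b|^2\ge y/\Delta)\le C/y$. By
the Paley--Zygmund inequality, $|\cG b|^2\ge\|\cG\|^2/(2N)$ with conditional
probability at least $1/C$. Hence
\begin{equation}\label{HS}
\PP\big(\|\cG\|^2\ge yN/\Delta\big)\le C/y\qquad(y\ge1).
\end{equation}
In case (a), the decay of the density also gives
\begin{equation}\label{low}
\PP\big(|\cG b|^2\le\sqrt N/y\big)\le C/y\qquad(1\le y\le\sqrt N).
\end{equation}

{\bf Step 2: Entries, for $r=0$.}
Let $\sqrt N\le\Lambda\le N^{9/10}$ and $\mathcal E=\{\|\cG\|\le\Lambda\}$. We claim
that for all deterministic unit vectors $u,v$,
\begin{equation}\label{iso}
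\E\big[|u^*(\cG-B)v|^4;\mathcal E\big]\le C(\Lambda/N)^4 .
\end{equation}
By the singular value decomposition we may take $A$ diagonal.

Consider first coordinate vectors. Let
$H=\left[\begin{smallmatrix}0&X\\X^*&0\end{smallmatrix}\right]$, $H_0=\E H$,
$\eta=1/\Lambda$ and $\mathcal R=(H-\ii\eta)^{-1}$. For $k\ne l$ let
$J=\{k,l,N+k,N+l\}$, and let $\mathcal R'=(H_{J^cJ^c}-\ii\eta)^{-1}$. Then
\[
\mathcal R_{JJ}=\big((H_0)_{JJ}+\Upsilon\big)^{-1},\qquad
\Upsilon=(H-H_0)_{JJ}-\ii\eta-H_{JJ^c}\mathcal R'H_{J^cJ}.
\]
The matrix $\mathcal R'-\mathcal R_{J^cJ^c}$ has rank at most $4$ and norm at most
$2\Lambda$. So $\mathcal E$ implies $\|\mathcal R'\|\le6\Lambda$. The four columns of
$H_{J^cJ}$ are independent Gaussian vectors, independent of $\mathcal R'$. Given
$\mathcal R'$, the mean of $H_{JJ^c}\mathcal R'H_{J^cJ}$ is
$\ii\eta\|\mathcal R'\|^2\,\I_4/(2N)$, and its fluctuation is $O(\|\mathcal R'\|/N)$
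in every $L^p$. Therefore $\E[\|\Upsilon\|^p;\mathcal E]\le C_p(\Lambda/N)^p$.

The quantity $\Psi=\|\mathcal R_{JJ}-(H_0)_{JJ}^{-1}\|_\op$ is at most $C\|\Upsilon\|$
when $\|\Upsilon\|\le1/(2C_0)$, and at most $\Lambda+C$ always. Using $p=4$ and
$p=40$, we get $\E[\Psi^4;\mathcal E]\le C(\Lambda/N)^4$. On $\mathcal E$, the matrix
$H^{-1}-\operatorname{Re}\mathcal R=\eta H^{-1}\operatorname{Im}\mathcal R$ lies
between $\pm\operatorname{Im}\mathcal R$. So
$\|(H^{-1})_{JJ}-(H_0)_{JJ}^{-1}\|_\op\le2\Psi$. This proves \eqref{iso} for every
entry of $\cG^\circ=\cG-B$.

For general $u,v$, the sum $\sum_k\bar u_kv_k\cG^\circ_{kk}$ satisfies \eqref{iso} by
Minkowski's inequality. The law of $X$ and the event $\mathcal E$ are invariant under
conjugation by diagonal sign matrices. Average over the signs and use that the
$L^4$ and $L^2$ norms of a quadratic Rademacher polynomial are comparable:
\[
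\E\Big[\Big|\sum_{k\ne l}\bar u_kv_l\cG^\circ_{kl}\Big|^4;\mathcal E\Big]
\le C\,\E\Big[\Big(\sum_{k,l}|u_kv_l|^2|\cG^\circ_{kl}|^2\Big)^2;\mathcal E\Big]
\le C\max_{k,l}\E\big[|\cG^\circ_{kl}|^4;\mathcal E\big].
\]
This proves \eqref{iso}.

Return to the original basis. Since $\|B\|_3^3\le CN\le CL_\Delta^3$, the choice
$\Lambda^2=yN/\Delta$ gives $\E[\|\cG\|_3^3;\mathcal E]\le Cy^{3/2}L_\Delta^3$.
Together with \eqref{HS}, this yields
\begin{equation}\label{l3}
\PP\big(\|\cG\|_3>y^mL_\Delta\big)\le C/y\qquad(1\le y\le N^{3/10})
\end{equation}
with $m=1$.

{\bf Step 3: Induction on $r$ in case (a).}
Unitary changes of the last $r$ rows and columns alter $\|\cG\|_3$ by a bounded
factor, so we may take $D$ diagonal. Let $\cG'$ be the inverse of the leading
$(N-1)\times(N-1)$ block. Let $b$ and $b'^*$ be the adjoining column and row, and put
$\sigma=X_{NN}-b'^*\cG'b$. Block inversion gives
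\[
\|\cG\|_3\le\|\cG'\|_3+(1+\|\cG'b\|_3)(1+\|b'^*\cG'\|_3)/|\sigma| .
\]
After multiplication by $\sqrt{N/(N-1)}$, the block satisfies (a) with $r-1$ in place
of $r$. Given $\cG'$, H\"older's inequality shows that $\|\cG'b\|_3^3$ and
$\|b'^*\cG'\|_3^3$ have mean at most $C\|\cG'\|_3^3/N$. Given everything but $b'$,
the variable $\sigma$ is Gaussian with variance $|\cG'b|^2/N$. So \eqref{low} gives
$|\sigma|\ge N^{-1/4}/y$ outside probability $C/y$. As $L_\Delta=N^{5/12}$, we obtain
\eqref{l3} for $r$ from \eqref{l3} for $r-1$, with $m$ replaced by $2m+4$.

Finally, \eqref{l3} gives $\PP(\|\cG\|_3>tL_\Delta)\le Ct^{-3/(10m)}$ for
$1\le t\le N$. For $t\ge N$ this probability is at most $C/t$, by \eqref{HS} and
$\|\cG\|_3\le\|\cG\|$. The lemma follows.
\end{proof}

Fix a circle $\Gamma=\{|z|=\varrho\}$. For functions on $\Gamma$ put
$\|f\|_\Gamma^3=\int_\Gamma(|f|^3+|f'|^3)\,|{\rm d}z|$. By the Sobolev inequality,
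$\sup|f|\le C\|f\|_\Gamma$ and $\|fg\|_\Gamma\le C\|f\|_\Gamma\|g\|_\Gamma$. For any
matrix $X$ define
\[
\cG(z)=(X-\eps z)^{-1},\qquad\cN(X)=\Big(\sum_{k,l}\|\cG_{kl}\|_\Gamma^3\Big)^{1/3},
\]
with $\cN(X)=\infty$ if $X/\eps$ has an eigenvalue on $\Gamma$.

\begin{lemma}\label{circle}
Suppose that $X_0-\eps z$ satisfies {\rm(a)} for all $|z|\le\varrho+1$, with $\eps$
as in Theorem \ref{thmG}, or satisfies {\rm(b)} for all such $z$, with
$\eps\le2N^{-1/2}$. Then $\PP(\cN(X)>KL_\Delta)\to0$ as $K\to\infty$, uniformly in
$N$, $\Delta$ and $X_0$.
\end{lemma}

\begin{proof}
By Theorem \ref{thmG} or Lemma \ref{res}, the eigenvalues of $X/\eps$ have bounded
mean density near $\Gamma$. Outside probability $C\delta_0$, the annulus $U$ of
half-width $2\delta_0$ around $\Gamma$ thus contains none of them. Then $\cG$ is
holomorphic in $U$, so $\|\cG(z)\|_3^q$ is subharmonic there. The mean value
inequality and Cauchy's estimate give
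$\cN(X)^q\le C(\delta_0)\int_U\|\cG(z)\|_3^q\dd^2z$. Apply Lemma \ref{res} and
Markov's inequality, and let first $K\to\infty$ and then $\delta_0\to0$.
\end{proof}

\subsection{Comparison}

Let $\mathbf m(X)=(m_0,\dots,m_d)$, where $m_k=\sum\lambda^k$ and $\lambda$ runs over
the eigenvalues of $X/\eps$ inside $\Gamma$. Let $\phi:\C^{d+1}\to[0,1]$ be smooth
with bounded derivatives.

\begin{proposition}\label{comp}
Let $X_0$ and $\eps>0$ be arbitrary. Let $\xi_{ij}$ be independent and centered, with
$\E|\xi_{ij}|^2\le1$. Let $g_{ij}$ be independent centered Gaussians with the same
covariances in $\R^2$. Define $X$ and $X^g$ from these entries by \eqref{model}. For
$0<L\le N^{9/20}$ and $\lambda=LN^{-7/6}$,
\[
\big|\E\phi(\mathbf m(X))-\E\phi(\mathbf m(X^g))\big|\le\PP(\cN(X^g)>L)
+CN^2\max_{i,j}\E\big[\psi(\lambda|\xi_{ij}|)+\psi(\lambda|g_{ij}|)\big]+\frac CN,
\]
where $C$ depends only on $\varrho$ and $\phi$.
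\end{proposition}

\begin{proof}
Take a smooth $\zeta:[0,\infty]\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on
$[8,\infty]$. Put $f(X)=\phi(\mathbf m(X))\,\zeta(\cN(X)^3/L^3)$.

{\bf Step 1: Changing one entry.}
Let $X$ be a deterministic matrix with $\cN(X)\le4L$. Define
\[
u_i^3=\sum_k\|\cG_{ki}\|_\Gamma^3,\qquad v_j^3=\sum_l\|\cG_{jl}\|_\Gamma^3,\qquad
t_{ij}(X)=\|\cG_{ji}\|_\Gamma+u_iv_j/L .
\]
Then
\begin{equation}\label{tsum}
\sum_{i,j}t_{ij}(X)^3\le CL^3,\qquad\text{and in particular}\quad t_{ij}(X)\le CL .
\end{equation}
Fix $i,j$, and write $t=t_{ij}(X)$ and $X^x=X+xe_ie_j^t$. There is a constant
$\delta_1>0$ such that for $|x|t\le\delta_1$ the matrix $X^x/\eps$ has no eigenvalue
on $\Gamma$, and
\[
\cG^x_{kl}=\cG_{kl}-\frac{x\,\cG_{ki}\cG_{jl}}{1+x\cG_{ji}},\qquad
m_k(X^x)=m_k(X)-\frac k{2\pi\ii}\oint_\Gamma z^{k-1}\log(1+x\cG_{ji})\dd z .
\]
The second formula is the argument principle applied to
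$\det(X^x-\eps z)=\det(X-\eps z)(1+x\cG_{ji})$. The first gives
$\cG_{ki}=(1+x\cG_{ji})\cG^x_{ki}$ and $\cG_{jl}=(1+x\cG_{ji})\cG^x_{jl}$. If
$\delta_1$ is small enough, we conclude that
\begin{equation}\label{stab}
|\cN(X^x)-\cN(X)|\le L,\qquad t_{ij}(X)\le C\,t_{ij}(X^x)\qquad(|x|t\le\delta_1).
\end{equation}

Both $(\cG^x-\cG)/L$, in the norm defining $\cN$, and $\mathbf m(X^x)-\mathbf m(X)$
are power series in $x$ whose $k$-th coefficient is at most $(Ct)^k$. The function
$z\mapsto|z|^3$ has a Lipschitz Hessian. So, by H\"older's inequality, the cube of an
$L^3$ norm has a second order Taylor expansion with cubic remainder. Hence there is
a quadratic polynomial $P$ in $x,\bar x$, with $|P(x)|\le C(1+|x|t)^2$, such that
$|f(X^x)-P(x)|\le C(|x|t)^3$ for $|x|t\le\delta_1$. As $0\le f\le1$,
\begin{equation}\label{taylor}
|f(X^x)-P(x)|\le C\psi(|x|t)\qquad\text{for all }x\in\C .
\end{equation}

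{\bf Step 2: Interpolation.}
Let $X(\omega)$ have independent entries built from $\xi_{ij}$ with probability
$\omega$ and from $g_{ij}$ otherwise. Let $X_{(ij)}$ be $X(\omega)$ with the random
part of entry $(i,j)$ removed. Then
\[
\frac{\rm d}{{\rm d}\omega}\E f(X(\omega))=\sum_{i,j}
\E\Big[f\big(X_{(ij)}^{\xi_{ij}/\sqrt N}\big)-f\big(X_{(ij)}^{g_{ij}/\sqrt N}\big)\Big].
\]
We bound this from below. Let $\mathcal E_{ij}=\{\cN(X_{(ij)})\le3L\}$.

Off $\mathcal E_{ij}$ we drop the first term, which is nonnegative. If the second
term is nonzero, its argument has $\cN\le2L$. Applying \eqref{tsum} and \eqref{stab}
to that matrix shows that $|g_{ij}|\ge\sqrt N/(CL)\ge N^{1/20}/C$. The total
contribution of such events is $O(1/N)$.

On $\mathcal E_{ij}$ we use \eqref{taylor} with $t=t_{ij}(X_{(ij)})$. The
expectations of $P$ cancel, because two moments match. Since
$\psi(\alpha u)\le(1+\alpha^3)\psi(u)$, the $(i,j)$ term is at most
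\[
C\,\E\big[\psi(\lambda|\xi_{ij}|)+\psi(\lambda|g_{ij}|)\big]\,
\Big(1+N^2L^{-3}\,\E\big[t_{ij}(X_{(ij)})^3;\mathcal E_{ij}\big]\Big)
\]
in absolute value. With probability at least $3/4$, independently of $X_{(ij)}$, the
removed part has modulus at most $2/\sqrt N$. Then \eqref{stab} applies, and so
\[
\sum_{i,j}\E\big[t_{ij}(X_{(ij)})^3;\mathcal E_{ij}\big]
\le C\,\E\Big[\sum_{i,j}t_{ij}(X(\omega))^3;\ \cN(X(\omega))\le4L\Big]\le CL^3 .
\]

Let $\mathfrak e$ be the sum of the last two terms in the proposition. Integrating
over $\omega\in[0,1]$ gives
\[
\E\phi(\mathbf m(X))\ge\E f(X)\ge\E f(X^g)-\mathfrak e
\ge\E\phi(\mathbf m(X^g))-\PP(\cN(X^g)>L)-\mathfrak e .
\]
The same inequality for $1-\phi$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmU}{\rm(i)}]
For bounded $z$, the matrix $X_0-\eps z$ satisfies \eqref{ass} with a larger
constant, by \eqref{BB}. Apply Proposition \ref{comp} with $L=KN^{5/12}$, so that
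$\lambda=KN^{-3/4}$. Gaussian entries satisfy \eqref{lind}. Letting $N\to\infty$ and
then $K\to\infty$, Lemma \ref{circle} shows that
$\E\phi(\mathbf m(X))-\E\phi(\mathbf m(X^g))\to0$.

By Theorem \ref{thmG}, $\mathbf m(X^g)$ converges in law to the power sums of the
points of $\mathcal P_\vartheta$ inside $\Gamma$. So does $\mathbf m(X)$, for every
$d$ and $\varrho$. A configuration of at most $d$ points is a continuous function of
$(m_0,\dots,m_d)$, and $m_0$ is tight. This proves convergence in law.

Finally, let $\mathfrak h(t)=t^{8/3}\PP(|\xi|\ge t)$. Then
\[
N^2\,\E\psi(N^{-3/4}|\xi|)=\int_0^\infty\psi'(u)u^{-8/3}\,\mathfrak h(N^{3/4}u)\dd u ,
\]
which tends to zero under \eqref{tail} by dominated convergence.
\end{proof}

\subsection{Necessity of the tail condition}

\begin{proof}[Proof of Theorem \ref{thmU}{\rm(ii)}]
In the coordinate $\sqrt N(\lambda/z_0-1)$, let $U_j$ be the unit disc centered at
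$3\ii j$. The GinUE edge process is determinantal with a Hermitian kernel, and it is
invariant under imaginary translations. So each $U_j$ is occupied with the same
probability $p_*>0$, and these events are pairwise negatively correlated, by
Fischer's inequality for the hole probabilities. By Chebyshev's inequality, the event
\[
\mathcal B_J=\{\text{at most $p_*J/2$ of $U_1,\dots,U_J$ are occupied}\}
\]
has probability at most $4/(p_*^2J)$ for this process.

We will find a constant $K$, a sequence of pairs $(N,z_0)$, and events $\mathcal E$
with $\PP(\mathcal E)\to e^{-K}$, such that
\begin{equation}\label{goal}
\limsup\PP(U_j\text{ is occupied}\mid\mathcal E)\le p_*/4\qquad\text{for each }j .
\end{equation}
Markov's inequality then gives $\liminf\PP(\mathcal B_J)\ge e^{-K}/2$ for all $J$,
which rules out convergence.

{\bf Step 1: Truncation.}
Since $\limsup\mathfrak h>0$, there is a sequence $\ell\to\infty$ along which
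$\mathfrak h(\ell)\ge1/C$ and $\sup_{t\le\ell}\mathfrak h(t)\le C\mathfrak h(\ell)$.
Here and below $C$ does not depend on $K$. Put
\[
p=\PP(|\xi|\ge\ell),\qquad N=\lceil\sqrt{K/p}\,\rceil,\qquad
\Delta=\E[|\xi|^2;|\xi|\ge\ell],\qquad\mathcal E=\{\max|\xi_{ij}|<\ell\}.
\]
Then $\PP(\mathcal E)\to e^{-K}$, $\Delta\to0$, $\sqrt N/\ell\to0$, and
\begin{equation}\label{Delta}
\Delta\ge p\ell^2=\mathfrak h(\ell)^{3/4}p^{1/4}\ge K^{1/4}N^{-1/2}/C .
\end{equation}
Given $\mathcal E$, the entries are i.i.d.\ copies of $\mu+\xi'$, where $\xi'$ is
centered and $|\mu|\le2\Delta/\ell$. Moreover,
\[
\sigma^2:=\E|\xi'|^2=1-\Delta+o(\Delta),\quad|\E\xi'^2|\le2\Delta,\quad
\E|\xi'|^3\le C\int_0^\ell t^{-2/3}\mathfrak h(t)\dd t\le Cp\ell^3 .
\]
The mean contributes to $N^{-1/2}\Xi$ a rank one matrix of norm
$|\mu|\sqrt N=o(\Delta)$. Passing to a subsequence, we are in one of two cases.

{\bf Step 2: The case $\Delta\le N^{-1/3}$.}
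Take $z_0=1$. The Gaussian matching $\xi'$ is $\alpha g_\C+\beta g_\R$, where $g_\C$
and $g_\R$ are independent standard complex and real Gaussians,
$\beta^2=\E\xi'^2$, and $\alpha^2=\sigma^2-|\beta|^2$. We condition on the real part
and include it in the deformation.

Let $A_z$ be the sum of this part, the mean and $-z\I$, for $z$ within $3N^{-1/2}$ of
the point corresponding to the center of $U_j$. A normalized real Ginibre matrix $E$
has bounded norm with probability $1-o(1)$. It satisfies $\langle E\rangle=O(1/N)$,
$\langle E^2\rangle\to0$ and $\langle E^*E\rangle\to1$ in probability. Expanding
$A_z^{-1}$ to second order, we get with probability $1-o(1)$ that
\[
\alpha^2\langle|A_z|^{-2}\rangle=\alpha^2\big(1+|\beta|^2+o(\Delta)+O(N^{-1/2})\big)
=1-\Delta+o(\Delta)+O(N^{-1/2}).
\]
For large $K$, \eqref{Delta} shows that $A_z/\alpha$ satisfies (b). By Lemma
\ref{res}, $U_j$ is occupied in the Gaussian model with probability at most
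$C/(\sqrt N\Delta)+o(1)\le CK^{-1/4}+o(1)$.

Apply Proposition \ref{comp} to the boundary of $U_j$, with $d=0$ and $L=K'L_\Delta$.
By Lemma \ref{circle}, we can fix $K'$, independently of $K$ and $j$, so that the
first error term is at most $p_*/8+o(1)$. By \eqref{Delta}, the second is at most
\[
CN^{-3/2}L^3\,\E|\xi'|^3\le CK'^3N^{-1}\Delta^{-3/2}p\ell^3
\le CK'^3N^{-1}p^{-1/2}\le CK'^3K^{-1/2}.
\]
So \eqref{goal} holds when $K$ is large.

{\bf Step 3: The case $\Delta>N^{-1/3}$.}
Here we use the second moment of the characteristic polynomial, as in \cite{BCG}, and
Jensen's formula, as in \cite{MR}. A determinant is affine in each entry. Hence
$\E|\det|^2$ depends only on the means and the variances of the entries, and it is
given by \eqref{dual1} after rescaling by $\sigma$. Let $|z|=\varrho:=1-\Delta/4$, and
let $A_z$ be the mean minus $z\I$. Then
\[
\E\big[|\det(N^{-1/2}\Xi-z)|^2\mid\mathcal E\big]
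\le\frac{|\det A_z|^2}{1-\sigma^2\langle|A_z|^{-2}\rangle}\le\frac{C\varrho^{2N}}\Delta .
\]
Jensen's formula and the concavity of the logarithm give
$2\,\E[\sum_\lambda\log^+(|\lambda|/\varrho)\mid\mathcal E]\le\log(C/\Delta)$.

Each eigenvalue with $|\lambda|\ge1-N^{-1/2}$ contributes at least $\Delta/8$ to the
sum, so their expected number is $O(N^{1/3}\log N)$. Only such eigenvalues can lie in
a disc $U_j$, and each does so for a fraction $O(N^{-1/2})$ of the points $z_0$. For
a suitable $z_0$, the expected number of eigenvalues in $\bigcup_{j\le N^{1/10}}U_j$
is therefore $O(N^{-1/15}\log N)$. This proves \eqref{goal}.
\end{proof}

\begin{remark}\label{lac}
Let $r=0$ and $\vartheta_N\to\vartheta$. For any such sequence of deformations,
critical or not, the condition $\PP(|\xi|\ge t)=O(t^{-8/3})$ is insufficient.

Let $N_k=2^{2^k}$. Let $\xi$ have a uniform phase, and modulus $KN_k^{3/4}$ with
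probability $pN_k^{-2}$ for each large $k$. Otherwise let its modulus be the constant
that makes $\E|\xi|^2=1$. For $N=N_k$, all entries are smaller than $KN^{3/4}$ with
probability tending to $e^{-p}$. Given this event, they satisfy \eqref{lind} and have
variance $1-(pK^2+o(1))N^{-1/2}$. After rescaling, Theorem \ref{thmU}(i) applies with
$\hat\tau$ lowered by at least $pK^2/C$. By \eqref{rho1}, for small $p$ and large $K$
the unit disc is then empty with unconditional probability close to $1$. Under
$\mathcal P_\vartheta$ this probability is a fixed number less than $1$.
\end{remark}

\section{Proof of Theorem \ref{thmD}}\label{sec5}

After a rotation we may assume that $\chi$ is real. In \eqref{rho}, replace each
$\overline{\hat z_j}$ by an independent variable $w_j$, and write $p_j=(z_j,w_j)$.
The quartic part of $\Tr S^2$ is at least $\|T\|^4/n$, so the integral defines a
symmetric entire function $\rho^{(n)}(p_1,\dots,p_n)$. It vanishes whenever two of
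the $w_j$ coincide. Put
\[
g_n=\rho^{(n)}(p_1,\dots,p_n)\Big/\prod_j\rho^{(1)}(p_j),\qquad\Phi=1-g_2 .
\]
Call $\{p,p'\}$ a \emph{pair} if the two points have the same $w$-coordinate.

\begin{lemma}\label{cross}
The function $g_2$ is not identically zero. For generic pairs $\{p,p'\}$ and
$\{q,q'\}$,
\begin{equation}\label{rank}
\Phi(p,q)\Phi(p',q')\ne\Phi(p,q')\Phi(p',q).
\end{equation}
\end{lemma}

\begin{proof}
Put $z_j=\zeta x_j$ and $w_j=\zeta y_j$, with real $x_j,y_j$ and $\zeta^2=\ii t$,
$t\to+\infty$. Define
\[
\sigma_{ij}=\chi x_i^2+x_iy_j+\chi y_j^2,\qquad d_j=\chi(x_1+x_2)+y_j,\qquad
\tilde d_j=\chi(y_1+y_2)+x_j,
\]
and $\Theta=\sigma_{22}+d_1\tilde d_1$. Then
$s_{ij}:=s(z_i,w_j)=\hat\tau+\ii t\sigma_{ij}$, and for $n=2$,
\[
\tfrac12\Tr S^2=\tfrac12(s_{11}^2+s_{22}^2)+(\hat\tau+\ii t\Theta)|T_{12}|^2
+\tfrac12|T_{12}|^4 .
\]
The determinant $\det\mathcal K$ is a polynomial in $\zeta$ of degree $2n^2$, with
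leading coefficient
\[
\prod_{i,j=1}^n\big(\chi(x_i+x_j)+y_j\big)\big(\chi(y_i+y_j)+x_j\big).
\]
So, after removing the factors $e^{-s_{jj}^2/2}$, each power of $\zeta$ multiplies
the integral of a fixed Schwartz function against
$\exp\ii t(\sum\sigma_{ji}|Y_{ij}|^2-\Theta|T_{12}|^2)$. The same holds for $n=1$,
without $T$. For generic $x,y$ the phase is a nondegenerate quadratic form, and
stationary phase gives
\begin{equation}\label{glim}
\lim_{t\to\infty}g_2(p_1,p_2)
=\frac{(x_1-x_2)(y_1-y_2)\,d_1d_2\tilde d_1\tilde d_2}{\Theta\,\sigma_{12}\sigma_{21}} .
\end{equation}

Suppose that equality held identically in \eqref{rank}. Then, for $y_1=1$ and
$y_2=2$, one minus the right side of \eqref{glim} would be a product
$f_1(x_1)f_2(x_2)$ of rational functions. Its reduced denominator would have no
irreducible factor involving both variables.

But $\Theta$ is such a factor in $\R[x_1,x_2]$. If $\chi\ne0$, its quadratic part
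$\chi(x_1^2+x_1x_2+x_2^2)$ is definite. So $\Theta$ is irreducible, while the
numerator is a product of factors of degree at most one. If $\chi=0$, then
$\Theta=x_1+2x_2$ and the numerator is a constant multiple of $(x_1-x_2)x_1x_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
Lin and Sturmfels \cite[Theorem 1]{LS} proved that the set of vectors of principal
minors of complex $m\times m$ matrices is closed in $\C^{2^m}$, and hence is an
algebraic variety. Suppose that a kernel exists. The equations of this variety for
$m=6$ then hold for the values of the $\rho^{(n)}$ on the subsets of almost every
six points with $w_j=\bar z_j$. By analytic continuation they hold for all
$p_1,\dots,p_6\in\C^2$. So for any six points at which $\rho^{(1)}\ne0$, there is a
$6\times6$ matrix $K$ with unit diagonal whose principal minors are the $g_n$.

Choose the six points as three generic pairs. Then \eqref{rank} holds for any two of
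the pairs. Moreover,
\begin{equation}\label{gen}
g_3(p,q,q')\ne g_2(p,q)\,g_2(p,q')
\end{equation}
whenever $p$ is in one pair and $q\ne q'$ are outside that pair. Indeed, \eqref{gen}
is a generic condition, because at $q=q'$ it reads $0\ne g_2(p,q)^2$.

Every principal minor containing a pair $\{p,p'\}$ vanishes. In particular
$K_{pp'}K_{p'p}=1$, and after a diagonal conjugation $K_{pp'}=K_{p'p}=1$ for all
three pairs. For $q$ outside the pair put
\[
\alpha_q=K_{p'q}-K_{pq},\qquad\beta_q=K_{qp'}-K_{qp}.
\]
The minor on $\{p,p',q\}$ equals $-\alpha_q\beta_q$, so $\alpha_q\beta_q=0$. Suppose
that $\alpha_q\ne0$ and $\beta_{q'}\ne0$, so that $q\neq q'$. The minor on
$\{p,p',q,q'\}$ then equals $\alpha_q\beta_{q'}(K_{qq'}-K_{qp}K_{pq'})$, and the last
factor must vanish. This makes the Schur complement of $p$ in $\{p,q,q'\}$
triangular, which contradicts \eqref{gen}. Hence each pair has either two equal rows
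or two equal columns.

Two of the three pairs, say $\{p,p'\}$ and $\{q,q'\}$, are of the same kind. After a
transposition, both have equal rows. For $x\in\{p,p'\}$ and $y\in\{q,q'\}$ we get
$\Phi(x,y)=K_{xy}K_{yx}=K_{py}K_{qx}$. This is a function of $x$ times a function of
$y$, which contradicts \eqref{rank}.
\end{proof}

\end{document}
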